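\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{assV}{Assumption V}
\newtheorem*{assL}{Assumption L}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\renewcommand{\L}{\mathrm L}
\newcommand{\W}{\mathrm W}
\renewcommand{\H}{\mathrm H}
\renewcommand{\S}{\mathrm S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\D}{\mathsf D}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
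\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}

\title[Analyticity and maximal regularity for elliptic systems]{Analyticity and maximal regularity for elliptic systems on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether semigroup bounds on $\L^p$ imply maximal regularity for elliptic systems in divergence form with complex bounded measurable coefficients. On an arbitrary open set, with Dirichlet, Neumann or mixed boundary conditions, we prove that a bounded semigroup on $\L^{p_0}$ yields a bounded $\H^\infty$-calculus on $\L^p$ for all $p$ strictly between $2$ and $p_0$. The endpoint cannot be included. We construct a uniformly elliptic scalar Neumann problem on a bounded domain that generates an analytic semigroup on $\L^p$ without maximal regularity. Thus Brezis' maximal regularity question has a negative answer even for elliptic differential operators. If the Neumann boundary is Lipschitz, then the interval of semigroup bounds is open and no such example exists. We also obtain positive analytic semigroups on $\ell^p$, $p\ne2$, without maximal regularity.
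\end{abstract}
\maketitle

\section{Introduction and main results}

The $\L^p$-theory of a parabolic equation rests on three properties of its elliptic part: generation of an analytic semigroup, maximal regularity, and a bounded $\H^\infty$-calculus of angle less than $\pi/2$. Each follows from the next. We investigate the converse implications for $m\times m$ systems
\[
 Lu=-\sum_{i,j=1}^d\partial_i(a_{ij}\partial_ju)-\sum_{i=1}^d\partial_i(a_{i0}u)+\sum_{j=1}^da_{0j}\partial_ju+a_{00}u
\]
on an open set $\Omega\subseteq\R^d$. The coefficients are complex, bounded and measurable, and each component of $u$ carries Dirichlet, Neumann or mixed boundary conditions. Boundary conditions and ellipticity are specified by Assumptions V and L in Section~\ref{S2}, which are in force throughout. All three properties hold on $\L^2$. Following \cite{Au,Eg}, we put
\[
 \cJ(L):=\Big\{p\in(1,\infty):\sup_{t>0}\|\e^{-tL}\|_{p\to p}<\infty\Big\}.
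\]

Brezis asked whether every generator of an analytic semigroup on $\L^p$, $1<p<\infty$, has maximal regularity. Kalton and Lancien \cite{KL} showed that the answer is no. Fackler \cite{Fa1} found consistent analytic semigroups on all these spaces that have maximal regularity only for $p=2$. These examples are multipliers of conditional Schauder bases. We know of no earlier example given by an elliptic differential operator.

For differential operators there are two kinds of positive results. The first uses the Calder\'on--Zygmund theory of Blunck and Kunstmann \cite{BK} and gives a bounded $\H^\infty$-calculus in the interior of $\cJ(L)$. See Auscher \cite{Au} for $\R^d$, Egert \cite[Thm.~1.3]{Eg} for bounded domains with Lipschitz charts near the Neumann boundary, and Bechtel \cite{Be} for sets that are locally uniform there. This method needs Sobolev embeddings. The second kind is due to Carbonaro and Dragi\v cevi\'c \cite{CD}. It allows arbitrary open sets, but concerns scalar $p$-elliptic operators, whose semigroups are contractive on $\L^p$.

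Our first result needs neither geometry nor contractivity. Let $\omega<\pi/2$ be the angle of accretivity of $L$, let $\S_\nu=\{z\neq0:|\arg z|<\nu\}$, and put
\[
 M_{p,\nu}:=\sup_{|\arg z|\ge\nu}\|z(z-L)^{-1}\|_{p\to p},\qquad
 \omega_p:=\inf\{\nu\in(\omega,\pi):M_{p,\nu}<\infty\}.
\]

\begin{theorem}\label{A}
Let $\Omega\subseteq\R^d$ be any open set, let $p_0\in\cJ(L)$, and let $p$ lie strictly between $2$ and $p_0$. Then $\omega_p<\pi/2$, and for every $\nu'\in(\omega_p,\pi)$ there is a constant $C$ such that
\begin{equation}\label{Hinf}
 \|\varphi(L)f\|_p\le C\|\varphi\|_\infty\|f\|_p\qquad(\varphi\in\H^\infty(\S_{\nu'}),\ f\in\L^2\cap\L^p).
\end{equation}
In particular, $L$ has maximal regularity on $\L^p(\Omega)^m$.
\end{theorem}

The constant depends on $\Omega$, the boundary conditions and $d$ only through ellipticity and resolvent bounds, see Proposition~\ref{P:main}. For self-adjoint $L$ we have $\omega=0$, so the angle of the calculus equals the angle of sectoriality on $\L^p$. On rough domains, even the $\L^p$-spectrum of the Neumann Laplacian can depend on $p$ \cite{Ku}.

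Our second result shows that $p=p_0$ has to be excluded, even if the semigroup is analytic there. Let $2_*=2d/(d+2)$ and $2^*=2d/(d-2)$.

\begin{theorem}\label{C}
Let $d\ge3$ and $p\in(2_*,2^*)$, $p\ne2$. There are a bounded domain $\Omega\subseteq\R^d$ and a measurable function $a:\Omega\to\{\Re z>0\}$ taking finitely many values such that
\[
 L=1-\div(a\nabla\,\cdot\,)\quad\text{with form domain }\W^{1,2}(\Omega)
\]
has the following properties. The operator $-L$ generates a bounded analytic semigroup on $\L^p(\Omega)$, but on this space $L$ has neither maximal regularity nor a bounded $\H^\infty$-calculus of any angle.
\end{theorem}

By Theorem~\ref{A}, this $p$ is an endpoint of $\cJ(L)$. The domain consists of infinitely many rooms separated by flat walls with small openings. We do not treat $d=2$ or exponents outside $(2_*,2^*)$.

The results of \cite{Eg} leave the endpoints of $\cJ(L)$ undecided. In the geometry considered there, they never belong to $\cJ(L)$. The spaces $\W^{1,p}_{D_k}(\Omega)$ below are recalled in Section~\ref{S2}.

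\begin{theorem}\label{B}
Let $\Omega\subseteq\R^d$, $d\ge2$, be a bounded domain and let $L$ have form domain $\prod_k\W^{1,2}_{D_k}(\Omega)$. Suppose that $\Omega$ has bi-Lipschitz boundary charts around the closure of $\bigcup_k(\partial\Omega\setminus D_k)$, as in Assumption N of \cite{Eg}.
\begin{enumerate}
\item[(i)] The interval $\cJ(L)$ is open. Hence, for $1<p<\infty$, $L$ has a bounded $\H^\infty$-calculus of angle less than $\pi/2$ on $\L^p$ if and only if $p\in\cJ(L)$.
\item[(ii)] Suppose also the Ahlfors regularity Assumptions D and $\Omega$ of \cite{Eg}, and let $1<p<2$. Then $L^{1/2}$ extends to an isomorphism $\prod_k\W^{1,p}_{D_k}(\Omega)\to\L^p(\Omega)^m$ if and only if $p\in\cJ(L)$.
\end{enumerate}
\end{theorem}

For pure Dirichlet conditions the hypothesis on charts is void.

The construction for Theorem~\ref{C} starts from an explicit Markov chain, which has a further consequence. Analytic semigroups on $\L^p$ that are positive and contractive have maximal regularity \cite{We2}. Fackler \cite{Fa2} showed that positivity alone does not suffice on $\ell^p(\ell^q)$, $p\ne q$. We are not aware of an earlier example on an $\L^p$-space.

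\begin{theorem}\label{D}
For every $p\in(1,\infty)$, $p\ne2$, there is a positive bounded analytic $C_0$-semigroup on $\ell^p$ without maximal regularity.
\end{theorem}

Let us describe the proofs. Section~\ref{S3} contains off-diagonal estimates in which capacity replaces distance. They decay with a small power only, which cannot compensate for the growth of the exceptional sets at a fixed scale. We gain this growth back by comparing with a much coarser scale, at a logarithmic cost. The argument is guided by Figiel's estimate for shifts of the Haar system \cite{Fi} and by the Burkholder--Rosenthal inequality \cite{Bu}, although neither is used. Theorem~\ref{A} follows in Section~\ref{S4}, and Theorem~\ref{B} is proved in Section~\ref{S5}. The counterexample is built in three stages: triangular matrices in Section~\ref{S6}, electrical networks with complex conductances in Section~\ref{S7}, and domains in Section~\ref{S8}.

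\section{Notation and background}\label{S2}

Inner products in $\L^2$ are denoted by $(\cdot,\cdot)$. For an operator on $\L^2$, the norm $\|\cdot\|_{p\to q}$ is computed on $\L^2\cap\L^p$. We refer to \cite{Ha} for the functional calculus. The class $\H_0^\infty$ consists of the bounded holomorphic functions with power decay at $0$ and $\infty$. We fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1/8]$ and $\chi=1$ on $[1/4,\infty)$.

\subsection{Boundary conditions}
The form domain is $V=V_1\times\dots\times V_m$.

\begin{assV}
The spaces $V_1,\dots,V_m$ and an auxiliary space $V_0$ are closed in $\W^{1,2}(\Omega)$, invariant under conjugation, and satisfy $\W^{1,2}_0(\Omega)\subseteq V_k\subseteq V_0$. If $0\le k\le m$, if $u\in V_k$ and $v\in V_0$ are real, and if $F\in C^1(\R^2;\R)$ has bounded gradient and $F(0,\cdot)=0$, then $F(u,v)\in V_k$.
\end{assV}

This holds if $V_0=\W^{1,2}(\Omega)$ and each $V_k$ is $\W^{1,2}(\Omega)$ or $\W_0^{1,2}(\Omega)$. For closed $D\subseteq\partial\Omega$, let $\W^{1,p}_D(\Omega)$ be the closure of $C_0^\infty(\R^d\setminus D)|_\Omega$ in $\W^{1,p}(\Omega)$. The assumption also holds for $V_0=\W^{1,2}_\emptyset(\Omega)$ and $V_k=\W^{1,2}_{D_k}(\Omega)$ with arbitrary closed sets $D_k\subseteq\partial\Omega$. In both cases one approximates $u$ and $v$ and uses the chain rule and weak compactness.

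Let $-\Delta_k$ be associated with the form $\|\nabla u\|_2^2$ on $V_k$. Put $H_k=1-\Delta_k$ and $H=\operatorname{diag}(H_1,\dots,H_m)$. By the Beurling--Deny criteria, $\e^{t\Delta_k}$ is positive and contractive on every $\L^p$, $1\le p\le\infty$, see \cite[Ch.~2]{Ou}.

\subsection{The divergence form operator}
Let $\D u=(u,\nabla u)$ and $A=(a_{ij})_{0\le i,j\le d}$, and let $\Lambda$ be the essential supremum of the operator norm of $A$. Then $L$ is associated with the form $\fa(u,v)=(A\D u,\D v)$ on $V$.

\begin{assL}
There is $\lambda>0$ with $\Re\fa(u,u)\ge\lambda\|\D u\|_2^2$ for all $u\in V$.
\end{assL}

We let $\omega$ be the supremum of $|\arg\fa(u,u)|$ for $u\neq0$. For $|\arg z|\ge\nu>\omega$ we have
\begin{equation}\label{coer}
 |\fa(u,u)-z(u,u)|\gtrsim\|\D u\|_2^2+|z|\|u\|_2^2\qquad(u\in V).
\end{equation}
The operators $L^*$ and $H$ are in the same class as $L$. Put $\Theta(z)=z(1+z)^{-2}$.

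\begin{lemma}\label{L:orth}
We have $\|\Theta(t^2L)\Theta(s^2H)\|_{2\to2}\lesssim\min\{s/t,t/s\}$ for $s,t>0$, and likewise for $L^*$.
\end{lemma}

\begin{proof}
By \eqref{coer}, the operators $t\D(1+t^2L^*)^{-1}$ and $s\D(1+s^2H)^{-1}$ are uniformly bounded on $\L^2$. Hence
\[
 |(\Theta(t^2L)\Theta(s^2H)f,g)|=t^2|\fa(\Theta(s^2H)f,(1+t^2L^*)^{-2}g)|\lesssim\frac ts\|f\|_2\|g\|_2.
\]
The bound $s/t$ follows in the same way from the form of $H$.
\end{proof}

\subsection{Maximal regularity}\label{S:MR}
Let $-B$ generate an analytic semigroup on an $\L^p$-space, $1<p<\infty$. We say that $B$ has \emph{maximal regularity} if the solution of $u'+Bu=f$, $u(0)=0$, satisfies $Bu\in\L^2(0,1;\L^p)$ for all $f\in\L^2(0,1;\L^p)$.

Let $\IC_+=\{z\ne0:\Re z\ge0\}$ and $R_B(z)=z(z+B)^{-1}$. We put $\fs(B)=\sup_{z\in\IC_+}\|R_B(z)\|$ and let $\fr(B)$ be the best constant in
\begin{equation}\label{Rbd}
 \Big\|\Big(\sum_j|R_B(z_j)f_j|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p
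\end{equation}
for finite families of $z_j>0$ and $f_j\in\L^p$. Neither quantity changes if $B$ or the measure is multiplied by a positive constant.

If $\fs(B)<\infty$, then $-(1+B)$ generates an exponentially stable, bounded analytic $C_0$-semigroup. We use the following known necessary condition:
\begin{equation}\label{nec}
\parbox{0.82\textwidth}{If $\fs(B)<\infty$ and $1+B$ has maximal regularity or a bounded $\H^\infty$-calculus of some angle, then \eqref{Rbd} holds uniformly for $z_j\ge2$.}
\end{equation}
Indeed, exponential stability extends maximal regularity to the half-line \cite{Do}. Either hypothesis therefore gives $\fr(1+B)<\infty$, by \cite[Thm.~4.2]{We1} and \cite[Thm.~5.3]{KW}, and $R_B(z)=\frac z{z-1}R_{1+B}(z-1)$. Finally, \eqref{Rbd} is equivalent to the same estimate for $B^*$ on $\L^{p'}$. So it suffices to prove Theorems~\ref{C} and~\ref{D} for $p>2$, by violating the conclusion of \eqref{nec}.

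\section{Off-diagonal estimates}\label{S3}

In this section $\nu\in(\omega,\pi)$ is fixed. For $s>0$, let $\cR(s)$ be the absolutely convex hull of all products of at most nine operators of the form
\[
 z(z-L)^{-1}\quad(|\arg z|\ge\nu,\ |z|\ge s^{-2})\qquad\text{or}\qquad(1+t^2H)^{-1}\quad(0<t\le s).
\]
We apply Davies' perturbation method \cite{Da} with a small power of a supersolution as the weight. The connection between supersolutions and Hardy inequalities that makes this possible is classical, see for instance \cite{An}.

\begin{lemma}\label{L:cap}
There are $\eps,C>0$, depending only on $\lambda$, $\Lambda$ and $\nu-\omega$, with the following property. Let $s,\delta>0$ and $\psi\in V_0$ with $0\le\psi\le1$. Then the set $Z=\{|(1-s^2\Delta_0)^{-1}\psi-\psi|>\delta\}$ satisfies $|Z|\le\delta^{-2}s^2\|\nabla\psi\|_2^2$, and
\[
 \|\ind_{\{\psi=1\}\setminus Z}\,S\,\ind_{\{\psi=0\}\setminus Z}\|_{2\to2}\le C\delta^\eps\qquad(S\in\cR(s)).
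\]
\end{lemma}

\begin{proof}
The bound for $|Z|$ follows from the spectral theorem and Chebyshev's inequality. Put $w=\delta+(1-s^2\Delta_0)^{-1}\psi$. Then $\delta\le w\le1+\delta$ and
\[
 \int\nabla w\cdot\nabla\eta+s^{-2}w\eta\ge0\qquad(0\le\eta\in V_0).
\]
For real bounded $v\in V_0$, Assumption V allows us to take $\eta=v^2/w$. With $I=\|v\nabla\log w\|_2$ this gives $I^2\le2I\|\nabla v\|_2+s^{-2}\|v\|_2^2$, whence
\begin{equation}\label{hardy}
 \||v|\nabla\log w\|_2^2\le4\|\nabla v\|_2^2+2s^{-2}\|v\|_2^2.
\end{equation}
By truncation and summation over components, \eqref{hardy} holds for all $v\in V$. For $0<\eps\le1$, multiplication by $w^{\pm\eps}$ maps bounded elements of $V$ into $V$. By \eqref{hardy} and density, it is a bounded operator on $V$.

Let $u=(L-z)^{-1}f$, with $z$ as in the definition of $\cR(s)$, and let $v=w^\eps u$. Testing with $w^\eps v$ yields
\[
 \fa(w^{-\eps}v,w^\eps v)-z(v,v)=(w^\eps f,v).
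\]
By the product rule and \eqref{hardy},
\[
 |\fa(w^{-\eps}v,w^\eps v)-\fa(v,v)|\lesssim\eps(\|\D v\|_2^2+|z|\|v\|_2^2).
\]
For small $\eps$, \eqref{coer} now gives $|z|\|w^\eps u\|_2\lesssim\|w^\eps f\|_2$. The same argument applies to $H$, so $\|w^\eps Sf\|_2\lesssim\|w^\eps f\|_2$ for $S\in\cR(s)$. It remains to note that $w\le2\delta$ on $\{\psi=0\}\setminus Z$ and $w\ge1$ on $\{\psi=1\}\setminus Z$.
\end{proof}

We now let the scale vary. Equip $X=(0,\infty)\times\Omega$ with the measure $\mathrm dx\,\mathrm dy/y$, denoted by $|\cdot|_X$. A \emph{cutoff} is a function $\psi\in C^1((0,\infty);\L^2(\Omega))$ with $0\le\psi\le1$, $\psi(y)\in V_0$ for all $y$, and
\[
 \cE(\psi):=\int_Xy^2|\nabla_{y,x}\psi|^2<\infty.
\]
The next estimate resembles H\"older's inequality on a set of measure $\cE(\psi)$, although the sets involved may have infinite measure.

\begin{proposition}\label{P:cut}
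Let $2<p<q<\infty$ and $M_{q,\nu}<\infty$. Let $N\ge0$ and $\alpha,\beta\in[\e^{-N},\e^N]$. Suppose that $S_y\in\cR(\e^Ny)$ depends continuously on $y>0$ and that $\|S_y\|_{2\to2}\le\e^{-N}$. Put $(\mathbf Sg)(y)=S_yg(y)$. Given a cutoff $\psi$, let
\[
 E_0=\{(y,x):\psi(\alpha y,x)=0\},\qquad E_1=\{(y,x):\psi(\beta y,x)=1\}.
\]
Then
\[
 \|\ind_{E_1}\mathbf S\ind_{E_0}\|_{\L^p(X)\to\L^2(X)}\le C\e^{-cN}\cE(\psi)^{\frac12-\frac1p},
\]
where $C,c>0$ depend only on $m,p,q,\lambda,\Lambda,\nu-\omega$ and $M_{q,\nu}$.
\end{proposition}

\begin{proof}
For $j\ge1$ put $\psi_j(y)=\chi(\psi(\e^{N+j}y))\in V_0$. Let $Z_j'(y)$ be the set that Lemma~\ref{L:cap} associates with $\psi_j(y)$, $s=\e^Ny$ and $\delta=\e^{-j}$. The shift of scale cancels the factor $\delta^{-2}$:
\[
 \int_0^\infty|Z_j'(y)|\frac{\dd y}y\lesssim\int_0^\infty(\e^{N+j}y)^2\|\nabla_x\psi(\e^{N+j}y)\|_2^2\frac{\dd y}y\le\cE(\psi).
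\]
For $\gamma\in\{\alpha,\beta\}$, the fundamental theorem of calculus and Minkowski's inequality give
\[
 \|\psi(\gamma\,\cdot)-\psi(\e^{N+j}\,\cdot)\|_{\L^2(X)}\le(2N+j)\cE(\psi)^{1/2}.
\]
Let $Z_j$ consist of all $(y,x)$ for which $x\in Z_j'(y)$ or one of these two differences exceeds $1/8$ in modulus. Put $Y_0=\emptyset$ and $Y_j=Z_1\cup\dots\cup Z_j$. Then
\begin{equation}\label{Yj}
 |Y_j|_X\lesssim(N+j)^3\cE(\psi).
\end{equation}

Consider $T_j=\ind_{E_1\setminus Y_j}\mathbf S\ind_{E_0\setminus Y_j}$ for $j\ge0$. If $j\ge1$, then $\psi_j=0$ on $E_0\setminus Y_j$ and $\psi_j=1$ on $E_1\setminus Y_j$. Applying Lemma~\ref{L:cap} for each $y$, we get $\|T_j\|_{2\to2}\lesssim\min\{\e^{-N},\e^{-\eps j}\}$. Also $\|T_j\|_{q\to q}\lesssim1$, because all resolvents in the definition of $\cR(s)$ are uniformly bounded on $\L^q$. Interpolation provides $c>0$ with
\[
 \|T_j\|_{2\to2}+\|T_j\|_{p\to p}\lesssim\e^{-2c(N+j)}.
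\]
Now write
\[
 T_j-T_{j+1}=\ind_{Y_{j+1}}T_j+\ind_{X\setminus Y_{j+1}}T_j\ind_{Y_{j+1}}.
\]
We apply H\"older's inequality on $Y_{j+1}$, after $T_j$ in the first term and before $T_j$ in the second. By \eqref{Yj},
\[
 \|T_j-T_{j+1}\|_{p\to2}\lesssim\big((N+j+1)^3\cE(\psi)\big)^{\frac12-\frac1p}\e^{-2c(N+j)}.
\]
Since $T_j\to0$ on $\L^2(X)$, summation over $j$ gives the required bound for $T_0$.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{S4}

We prove the following quantitative statement.

\begin{proposition}\label{P:main}
Let $2<p<q<\infty$ and $\omega<\nu<\nu'<\pi$. If $M_{q,\nu}<\infty$, then \eqref{Hinf} holds with a constant that depends only on $m,p,q,\lambda,\Lambda,\nu,\nu-\omega$ and $M_{q,\nu}$.
\end{proposition}

Theorem~\ref{A} is deduced as follows. By duality we may assume $2<p<p_0$. For $\omega<\nu<\pi/2$, resolvent bounds outside $\S_\nu$ are equivalent to semigroup bounds on $\S_{\pi/2-\nu}$, up to an arbitrarily small loss in the angle. Stein interpolation of the semigroup between $\L^2$ and $\L^{p_0}$ gives $\omega_p<\pi/2$. Stein interpolation between $\L^p$ and $\L^{p_0}$ then gives $\limsup_{q\downarrow p}\omega_q\le\omega_p$. Thus, if $\nu'>\omega_p$, Proposition~\ref{P:main} applies for some $q>p$ and $\nu<\nu'$. Maximal regularity follows from the Dore--Venni theorem \cite{DV}.

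\subsection{Estimates for Poisson extensions}
For $f\in\L^2(\Omega)^m$ we write $\mathbf f(y)=y\partial_y\e^{-y\sqrt H}f$. The following is a version of Merryfield's lemma \cite{Me}.

\begin{lemma}\label{L:poisson}
Let $F\subseteq\Omega$ have finite measure, let $1\le l\le m$, and put $\phi(y)=\e^{-y\sqrt{H_l}}\ind_F$. For $\tau>0$, $2\le p\le\infty$ and $f\in\L^2\cap\L^p$ we have
\begin{align}
 \|\mathbf f\|_{\L^p(X)}&\lesssim\|f\|_p,\label{P1}\\
 \|\ind_{\{\phi\ge\tau/4\}}\mathbf f\|_{\L^2(X)}&\lesssim(|F|/\tau)^{\frac12-\frac1p}\|f\|_p,\label{P2}\\
 \int_X\ind_{\{\tau/8\le\phi\le\tau\}}\,y^2|\nabla_{y,x}\phi|^2&\lesssim\tau|F|.\label{P3}
\end{align}
The constants depend only on $m$.
\end{lemma}

\begin{proof}
Estimate \eqref{P1} follows from the spectral theorem for $p=2$, from the subordination formula for $p=\infty$, and by interpolation in between. For \eqref{P2} it likewise suffices to take $p=\infty$. So let $f\in\L^2(\Omega)$ be real with $|f|\le1$, and let $U(y)=\e^{-y\sqrt{H_k}}f$ for some $k$. Note that $|U|\le1$.

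Take $\varrho\in C_0^\infty(\R)$ with $\varrho(u)=u^2$ on $[-1,1]$. Take a smooth function $\Phi$ that vanishes on $(-\infty,0]$ and satisfies $\ind_{[1/8,1]}\le\Phi''\le\ind_{[0,2]}$. Put
\[
 G(u,v)=\varrho(u)\chi(v)^2+K\Phi(v).
\]
For $|u|\le1$ and a large absolute constant $K$, the Hessian form of $G$ at $(u,v)$, evaluated at $(\xi,\eta)\in\R^2$, is
\begin{equation}\label{hess}
 2\chi^2\xi^2+8u\chi\chi'\xi\eta+\big(u^2(\chi^2)''+K\Phi''\big)\eta^2\ \ge\ \chi(v)^2\xi^2+\ind_{[1/8,1]}(v)\eta^2.
\end{equation}
Let $\mathbf u=(U,\phi/\tau)$ and $g(y)=\int_\Omega G(\mathbf u(y))$. The second derivatives of $G$ are bounded, and $G$ and $\nabla G$ vanish at the origin. Hence $g$ is continuous on $[0,\infty)$ and $C^2$ on $(0,\infty)$, and $g$ and $g'$ decay exponentially.

Since $\partial_1G(0,\cdot)=0=\partial_2G(\cdot,0)$, Assumption V gives $\partial_1G(\mathbf u)\in V_k$ and $\partial_2G(\mathbf u)\in V_l$. Using $\partial_y^2\mathbf u=(H_kU,H_l\phi/\tau)$ and writing $\partial_0=\partial_y$, we obtain
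\[
 g''(y)=\int_\Omega\Big(\sum_{i=0}^d\nabla^2G(\mathbf u)\,\partial_i\mathbf u\cdot\partial_i\mathbf u+\nabla G(\mathbf u)\cdot\mathbf u\Big).
\]
The last term is non-negative, because $G$ is convex on the strip $|u|\le1$. On the other hand,
\[
 \int_0^\infty yg''(y)\dd y=g(0)=\int_\Omega G(f,\ind_F/\tau)\lesssim|F|/\tau,
\]
since $G(u,v)\lesssim v$ for $v\ge0$. Now \eqref{hess} gives both \eqref{P2} and \eqref{P3}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:main}}
By the convergence lemma and Fatou's lemma we may assume $\varphi\in\H_0^\infty(\S_{\nu'})$ and $\|\varphi\|_\infty\le1$. It suffices to prove
\begin{equation}\label{weak}
 |(\varphi(L)f,h)|\lesssim\|f\|_p|F|^{1-\frac1p},\qquad h=\ind_Fe_l,
\end{equation}
for all $p\in(2,q)$, all $F$ of finite measure and all standard basis vectors $e_l$ of $\IC^m$. Indeed, taking for $F$ the level sets of the real and imaginary parts of the components of $\pm\varphi(L)f$ gives weak type $(p,p)$. Marcinkiewicz interpolation then concludes.

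\subsubsection*{Step 1: A representation of $\varphi(L)$}
By Calder\'on's reproducing formula and the Cauchy integral, there is an absolute constant $c_1$ such that
\[
 \varphi(L)=c_1\int_0^\infty\!\!\int_{\partial\S_\nu}\varphi(\zeta/y^2)\Theta(\zeta)\,\Theta(y^2L)\,\zeta(\zeta-y^2L)^{-1}\,\Theta(y^2L)\frac{\dd\zeta}\zeta\frac{\dd y}y.
\]
By the spectral theorem, $f=c_2\int_0^\infty\Theta(\alpha^2y^2H)\mathbf f(\alpha y)\frac{\mathrm d\alpha}\alpha$ as an improper integral for each $y$, and similarly for $h$. Therefore
\begin{equation}\label{rep}
 (\varphi(L)f,h)=c_3\int_{\partial\S_\nu}\int_0^\infty\!\!\int_0^\infty\Big[\int_0^\infty(S_y\mathbf f(\alpha y),\mathbf h(\beta y))\frac{\dd y}y\Big]\frac{\dd\alpha}\alpha\frac{\dd\beta}\beta\frac{\dd\zeta}\zeta,
\end{equation}
where
\[
 S_y=\varphi(\zeta/y^2)\Theta(\zeta)\,\Theta(\beta^2y^2H)\Theta(y^2L)\,\zeta(\zeta-y^2L)^{-1}\,\Theta(y^2L)\Theta(\alpha^2y^2H).
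\]
Put $N=|\log\alpha|+|\log\beta|+|\log|\zeta||$. Lemma~\ref{L:orth} gives $\|S_y\|_{2\to2}\lesssim\e^{-N}$. Since $\mathbf f,\mathbf h\in\L^2(X)$, this also justifies the changes in the order of integration. As $\Theta(z)=(1+z)^{-1}-(1+z)^{-2}$, a fixed multiple of $S_y$ satisfies the hypotheses of Proposition~\ref{P:cut}.

\subsubsection*{Step 2: Decomposition along level sets}
Let $\phi$ be as in Lemma~\ref{L:poisson}. Then $0\le\phi\le1$ and $\mathbf h=y\partial_y\phi\,e_l$, which vanishes almost everywhere on $\{\phi=0\}$. As in the atomic decomposition of tent spaces \cite{CMS}, we write
\[
 \mathbf h=\sum_{\tau=1,\frac12,\frac14,\dots}\mathbf h_\tau,\qquad\mathbf h_\tau=\ind_{\{\tau/2<\phi\le\tau\}}\mathbf h.
\]
By \eqref{P3}, $\|\mathbf h_\tau\|_{\L^2(X)}\lesssim(\tau|F|)^{1/2}$, and $\psi=\chi(\phi/(2\tau))$ is a cutoff with $\cE(\psi)\lesssim|F|/\tau$. It equals $1$ where $\mathbf h_\tau\ne0$, and it vanishes on $\{\phi\le\tau/4\}$.

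Split $\mathbf f=\ind_{\{\psi\ne0\}}\mathbf f+\ind_{\{\psi=0\}}\mathbf f$. For the first part we use \eqref{P2} and the $\L^2$ bound for $S_y$. For the second we use Proposition~\ref{P:cut} and \eqref{P1}. The measure on $X$ is invariant under dilations in $y$, so we get
\begin{align*}
 \Big|\int_0^\infty(S_y\mathbf f(\alpha y),\mathbf h_\tau(\beta y))\frac{\dd y}y\Big|
 &\lesssim\e^{-cN}(|F|/\tau)^{\frac12-\frac1p}(\tau|F|)^{\frac12}\|f\|_p\\
 &=\e^{-cN}\tau^{\frac1p}|F|^{1-\frac1p}\|f\|_p.
\end{align*}
This is summable in $\tau$, and $\e^{-cN}$ is integrable in \eqref{rep}. Thus \eqref{weak} holds. \qed

\begin{remark}
Suppose that $L$ has no lower order terms and satisfies only $\Re\fa(u,u)\ge\lambda\|\nabla u\|_2^2$. After a dilation of $\Omega$, the operator $\eps^{-1}(L+\eps)$ satisfies Assumption L with constants independent of $\eps>0$. Letting $\eps\to0$, we obtain Proposition~\ref{P:main} for $L$ and $\varphi\in\H_0^\infty$.
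\end{remark}

\section{Proof of Theorem~\ref{B}}\label{S5}

Put $\kappa=\frac d2(\frac12-\frac1p)$. We use the following facts from \cite[Props.~4.2 and 4.4]{Eg}, which hold for both $L$ and $L^*$.
\begin{itemize}
\item We have $\|\ind_F\e^{-tL}\ind_E\|_{2\to2}\lesssim\e^{-c\dist(E,F)^2/t}$.
\item If $2<p\in\cJ(L)$, then $\|\e^{-tL}\|_{2\to p}\lesssim t^{-\kappa}$.
\item Gaussian $\L^{p'}\to\L^2$ off-diagonal estimates for $\e^{-tL^*}$ imply the same for $\sqrt t\nabla\e^{-tL^*}$.
\end{itemize}
Reverse H\"older inequalities were used for an openness result on Riesz transforms in \cite{AC} and for resolvent bounds in \cite{To}. To apply them here, we need off-diagonal decay without loss in the exponent. We obtain it by an iteration reminiscent of \cite{Gr}.

\begin{lemma}\label{L:open}
If $2<p<\infty$ and $\|\e^{-tL}\|_{2\to p}\lesssim t^{-\kappa}$ for $t>0$, then $\cJ(L)$ contains an exponent larger than $p$.
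\end{lemma}

\begin{proof}
\emph{Step 1: Off-diagonal decay at the exponent $p$.} We claim that
\begin{equation}\label{OD}
 \|\ind_F\e^{-tL}\ind_E\|_{2\to p}\lesssim t^{-\kappa}\e^{-c\delta^2/t},\qquad\delta=\dist(E,F).
\end{equation}
We may assume $\delta^2\ge t$. Put $t_j=2^{-j}t$ and $\delta_j=c_02^{-j/4}\delta$, where $c_0$ is chosen so that $\sum_{j\ge1}\delta_j=\delta/2$. Let $E_j$ be the $(\delta_1+\dots+\delta_j)$-neighbourhood of $E$. Given $f_0$ supported in $E$ with $\|f_0\|_2=1$, define
\[
 f_j=\ind_{E_j}\e^{-t_jL}f_{j-1},\qquad g_j=\e^{-t_jL}f_{j-1}-f_j.
\]
Then $\|f_j\|_2\le1$ by contractivity, and $\|g_j\|_2\lesssim\exp(-c'2^{j/2}\delta^2/t)$. Moreover,
\[
 \e^{-tL}f_0=\sum_{j=1}^n\e^{-t_jL}g_j+\e^{-t_nL}f_n.
\]
The last term tends to $0$ in $\L^2(F)$ as $n\to\infty$. The sum has $\L^p$-norm at most a constant times $\sum_jt_j^{-\kappa}\exp(-c'2^{j/2}\delta^2/t)$, and \eqref{OD} follows.

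\emph{Step 2: A reverse H\"older inequality.} Let $B\subseteq\R^d$ be a ball of radius $r$ and let $z\in\IC_+$. Suppose that $u\in V$ satisfies $z(u,v)+\fa(u,v)=0$ for all $v\in V$ supported in $4B$. Extending $u$ by zero, we claim that
\begin{equation}\label{RH}
 \|u\|_{\L^p(B)}\lesssim r^{-2\kappa}\|u\|_{\L^2(4B)}.
\end{equation}
If $r>\operatorname{diam}\Omega$, then either $B\cap\Omega=\emptyset$ or $u=0$. So assume $r\le\operatorname{diam}\Omega$, and normalize $\|u\|_{\L^2(4B)}=1$.

Caccioppoli's inequality gives $\|\D u\|_{\L^2(3B)}\lesssim r^{-1}$. Take $\eta\in C_0^\infty(3B)$ with $0\le\eta\le1$, $\eta=1$ on $2B$ and $|\nabla\eta|\lesssim r^{-1}$. Then
\[
 z(\eta u,v)+\fa(\eta u,v)=\fa(\eta u,v)-\fa(u,\eta v)=(k_0,v)+(k_1,\D v)\qquad(v\in V),
\]
where $k_0,k_1$ are supported in $3B\setminus2B$ and $r^2\|k_0\|_2+r\|k_1\|_2\lesssim1$. For $h\in\L^2$ supported in $B$, put $v(s)=\e^{-s(\bar z+L^*)}h$. Differentiating $(\eta u,v(s))$ gives
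\[
 (u,h)=(\eta u,v(r^2))+\int_0^{r^2}\big((k_0,v(s))+(k_1,\D v(s))\big)\dd s.
\]
By the dual of \eqref{OD} and its version for the gradient, the right-hand side is $O(r^{-2\kappa}\|h\|_{p'})$. This proves \eqref{RH}.

\emph{Step 3: Self-improvement.} Let $u=R_L(z)f$, where $f$ vanishes on $9B$. Then \eqref{RH} holds on all balls $B'$ with $4B'\subseteq9B$. Gehring's lemma \cite[Ch.~V]{Gi} provides $q>p$, independent of $B$, $z$ and $f$, such that
\[
 |B|^{-1/q}\|u\|_{\L^q(B)}\lesssim|B|^{-1/2}\|u\|_{\L^2(8B)}.
\]
Shen's theorem \cite[Thm.~3.1]{Sh} states that an $\L^2(\R^d)$-bounded sublinear operator with this property is bounded on $\L^s$ for $2<s<q$, with a norm controlled by the constants in the hypotheses. We apply it to $f\mapsto|R_L(z)(\ind_\Omega fe_l)|$ for each $l$. It follows that $R_L(z)$ is uniformly bounded on $\L^s$ for $z\in\IC_+$, so $s\in\cJ(L)$.
\end{proof}

By \cite[Thm.~1.6]{Eg}, $2$ is an interior point of $\cJ(L)$. Lemma~\ref{L:open}, applied to $L$ and $L^*$, shows that $\cJ(L)$ is open. The rest of (i) follows from Theorem~\ref{A}.

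In (ii), sufficiency follows from openness and \cite[Thm.~1.2(i)]{Eg}. Conversely, suppose that $L^{1/2}$ extends to an isomorphism for the exponent $p$. The argument in \cite[Sec.~8.1]{Eg} shows that either $p\in\cJ(L)$ or $\|\e^{-tL}\|_{p\to2}\lesssim t^{\frac d4-\frac d{2p}}$. In the second case Lemma~\ref{L:open} for $L^*$ gives $p\in\cJ(L)$. \qed

\section{Triangular matrices: Proof of Theorem~\ref{D}}\label{S6}

From now on $2<p<\infty$ is fixed. As in \cite{KL,Fa1}, we use lacunary multipliers of a conditional basis. Ours is a discrete fractional integral of the standard basis, related to Babenko's example \cite{Ba}. Its partial sum projections are positive.

\begin{lemma}\label{L:matrix}
There is a constant $K$, depending only on $p$, such that for every $N$ there is a real lower triangular matrix $B$ on $\ell^p_N$ with non-positive off-diagonal entries and positive row sums that satisfies
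\[
 \fs(B)\le K,\qquad\fr(B)\ge K^{-1}\sqrt{\log N}.
\]
\end{lemma}

\begin{proof}
Write $(1-z)^{-1/2}=\sum_{j\ge0}m_jz^j$ and $(1-z)^{1/2}=1-\sum_{j\ge1}b_jz^j$. Then $m_j\simeq(j+1)^{-1/2}$ and $b_j=m_{j-1}-m_j\simeq j^{-3/2}$. Let $M$ be the lower triangular $N\times N$ matrix with entries $m_{j-k}$. Its inverse has diagonal entries $1$ and entries $-b_{j-k}$ below the diagonal.

Let $\Pi_n$ be the projection onto the first $n$ coordinates and put $P_n=M\Pi_nM^{-1}$. By triangularity,
\[
 P_n=P_n\Pi_n=\Pi_n-M(1-\Pi_n)M^{-1}\Pi_n.
\]
So $P_n-\Pi_n$ has non-zero entries only at positions $(n+u,n+1-v)$ with $u,v\ge1$. These entries are
\[
 0\le\sum_{i=0}^{u-1}m_{u-1-i}\,b_{v+i}\lesssim\frac{\sqrt u}{\sqrt v\,(u+v)}=:k(u,v).
\]
To see the bound, use $b_{v+i}\lesssim v^{-3/2}$ if $u\le v$, and split the sum at $i=u/2$ if $u>v$. Since $p>2$, we have
\[
 \sum_vk(u,v)v^{-1/p}\lesssim u^{-1/p},\qquad\sum_uk(u,v)u^{-1/p'}\lesssim v^{-1/p'}.
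\]
By Schur's test, $\|P_n\|_{p\to p}\lesssim1$. Let $\ind=(1,\dots,1)$. The vector $M^{-1}\ind=(m_{j-1})_j$ is positive, so $P_n\ind\le\ind$. Finally, $P_ne_n=Me_n$, which gives
\begin{equation}\label{logN}
 \sum_n|(P_ne_n)_j|^2=\sum_{i<j}m_i^2\simeq\log(j+1),\qquad\sum_n|(e_n)_j|^2=1.
\end{equation}

For $\Gamma>1$ let $\lambda_0=0$, $\lambda_n=\Gamma^{2n}$ for $1\le n\le N$, and $\lambda_{N+1}=\infty$. Put
\[
 B=M\operatorname{diag}(\lambda_1,\dots,\lambda_N)M^{-1}=\sum_{n=0}^{N-1}(\lambda_{n+1}-\lambda_n)(1-P_n).
\]
The sign conditions follow from $P_n\ge0$, $P_n\ind\le\ind$ and $P_0=0$. Moreover,
\[
 R_B(z)=\sum_{n=1}^N\Big(\frac z{z+\lambda_n}-\frac z{z+\lambda_{n+1}}\Big)P_n.
\]
For $z\in\IC_+$, the moduli of the coefficients sum to at most $\int_0^\infty|z||z+s|^{-2}\dd s\le\pi/2$. This bounds $\fs(B)$. As $\Gamma\to\infty$ we have $R_B(\Gamma^{2n+1})\to P_n$. So \eqref{logN} gives the lower bound for $\fr(B)$ when $\Gamma$ is large.
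\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Take these matrices $B_N$ with $\Gamma\ge2$, and let $B=\bigoplus_NB_N$ on $\ell^p$. Then $\fs(B)\le K$. The semigroup $\e^{-t(1+B)}$ is positive, because the off-diagonal entries are non-positive. Estimate \eqref{Rbd} fails for $z_j\ge2$, so \eqref{nec} concludes the proof. For $p<2$ take adjoints.
\end{proof}

\section{Networks with complex conductances}\label{S7}

Let $\theta<\pi/2$. A \emph{$\theta$-network} is a finite connected graph with masses $\mu_i>0$ at the vertices and non-zero conductances $c_{ij}=c_{ji}\in\overline{\S_\theta}$ on the edges. Put
\[
 (Cu)_i=\sum_{j\sim i}c_{ij}(u_i-u_j).
\]
This is the current leaving the vertex $i$ when the voltages are $u$. The \emph{generator} of the network is $\mu^{-1}C$, acting on $\ell^p(\mu)$. We will approximate the matrices of Lemma~\ref{L:matrix} by generators. The entries below the diagonal come from chains of resonant circuits that amplify voltages.

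\begin{proposition}\label{P:net}
There are $\theta<\pi/2$ and $K'$, depending only on $p$, such that there exist $\theta$-networks whose generators have $\fs\le K'$ and arbitrarily large $\fr$. The arguments of their conductances belong to a fixed finite set.
\end{proposition}

\begin{proof}
Fix $\kappa\in(2,p)$ and put $\sigma=2^{-\kappa}<1/4$ and $g=2\ii$. For $\gamma=\ii+\eps_0$ define
\[
 \gamma_1=-\gamma\big(1-g^{-1}+\sigma(1-g)\big),\qquad\gamma_2=-\gamma(1-g^{-1}).
\]
At $\eps_0=0$ their real parts are $\frac12-2\sigma$ and $\frac12$. So we can fix $\eps_0>0$ and $\theta<\pi/2$ with $\gamma,\gamma_1,\gamma_2\in\S_\theta$. Let $B$ be a matrix from Lemma~\ref{L:matrix}. Implicit constants below may depend on $B$ and on all choices made in earlier steps.

\subsubsection*{Step 1: The graph}
Let $n$ be a large multiple of $4$ and put $\delta=2^{-n(p-\kappa)/2}$. We start with a \emph{ground} vertex $0$ and \emph{main} vertices $j=1,\dots,N$ of masses $\mu_j=2^{-npj}$. Join $j$ to the ground with conductance $\mu_j\sum_kB_{jk}>0$.

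For every pair $k<j$ with $B_{jk}\ne0$ we add a \emph{ladder}. It has new vertices $w_1,\dots,w_\ell$, where $\ell=n(j-k)$, and we put $w_0=k$. With $c=\delta\mu_k$, its edges are as follows.
\begin{itemize}
\item For $1\le i\le\ell$, join $w_{i-1}$ to $w_i$ with conductance $c\sigma^i\gamma$.
\item Join $w_i$ to the ground with conductance $c\sigma^i\gamma_1$ if $1\le i<\ell$, and with conductance $c\sigma^\ell\gamma_2$ if $i=\ell$.
\item Join $w_\ell$ to $j$ with conductance $|B_{jk}|\mu_j$.
\end{itemize}
Let $C^0$ be the matrix $C$ without the row and column of the ground. Then $(C^0u,u)\in\overline{\S_\theta}\setminus\{0\}$ for $u\ne0$, and all Schur complements of $C^0$ inherit this property.

\subsubsection*{Step 2: Massless ladders}
Let $\widehat C$ be the Schur complement of $C^0$ on the main vertices. Thus $\widehat Cu$ is the current leaving them when the ground has voltage $0$ and no net current leaves any ladder vertex. Write $u_j=\mu_j^{-1/p}x_j$ and assume $|x_j|\le1$.

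Consider one ladder. If its last edge, from $w_\ell$ to $j$, were absent, then by the choice of $\gamma_1$ and $\gamma_2$ the voltage at $w_i$ would be $g^iu_k$. Note that $g^\ell=2^\ell=(\mu_k/\mu_j)^{1/p}$. Write the true voltage as $g^iu_k+\epsilon_i$, with $\epsilon_0=0$. Then $\epsilon$ solves the equations of the ladder with a single source $|B_{jk}|\mu_j(u_j-g^\ell u_k)$ at $w_\ell$. Testing with $\epsilon$ and taking real parts gives
\[
 c\sum_{i=1}^\ell\sigma^i|\epsilon_i|^2\lesssim\mu_j^{1-1/p}|\epsilon_\ell|,
\]
uniformly in $n$. Since $\mu_j/(c\sigma^\ell)=\delta^{-1}2^{-(p-\kappa)\ell}\le\delta$, we conclude that
\[
 |\epsilon_\ell|\lesssim\delta\mu_j^{-1/p},\qquad|\epsilon_1|\lesssim\delta\sigma^{\ell/2}\mu_j^{-1/p}\le\delta\mu_k^{-1/p}.
\]
So the current from $j$ into the ladder is $|B_{jk}|\mu_j^{1-1/p}(x_j-x_k+O(\delta))$. The current from $k$ into it is $O(\delta\mu_k^{1-1/p})$. Adding the currents to the ground, we find
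\[
 \mu^{1/p}(\mu^{-1}\widehat C)\mu^{-1/p}=B+O(\delta).
\]
The map $\mu^{1/p}:\ell^p(\mu)\to\ell^p_N$ is an isometry of lattices, and $B$ has positive spectrum. Hence, in these coordinates, $R_{\mu^{-1}\widehat C}\to R_B$ uniformly on $\IC_+$ as $n\to\infty$. We fix a large $n$.

\subsubsection*{Step 3: Masses for the ladder vertices}
We restore the ladder vertices one at a time. At each stage we have a Schur complement $\left[\begin{smallmatrix}C_{11}&C_{12}\\C_{21}&c'\end{smallmatrix}\right]$ of $C^0$, whose last index is the new vertex. The matrix of the previous stage is $C'=C_{11}-C_{12}C_{21}/c'$, with masses $\mu$ already chosen.

Give the new vertex mass $\eps$. For $z\in\IC_+$ put $t=z\eps/(z\eps+c')$. Then $|t|\le1/\cos\theta$ and $|t|\lesssim|z|\eps$. The resolvent family of the new generator maps $(f,f_*)$ to $(u,u_*)$, where
\begin{align*}
 u_*&=tf_*-(1-t)C_{21}u/c',\\
 (z\mu+C')u&=z\mu f-t\,(C_{12}f_*+C_{12}C_{21}u/c').
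\end{align*}
If $(f,f_*)$ has norm one, then $|f_*|\le\eps^{-1/p}$. Using $\|(z\mu+C')^{-1}\|\lesssim|z|^{-1}$, we get
\[
 u=R_{\mu^{-1}C'}(z)f+O(\eps^{1-1/p}),\qquad\eps^{1/p}|u_*-tf_*|=O(\eps^{1/p}).
\]
Thus the new family differs from $R_{\mu^{-1}C'}(z)\oplus t$ by $o(1)$ in operator norm as $\eps\to0$, uniformly in $z$. After finitely many stages we reach $C^0$. Let $R^0$ be the corresponding family.

\subsubsection*{Step 4: Mass for the ground}
Give the ground a large mass $\mu_0$. The family of the full network maps $(f_0,f)$ to $(u_0,u)$, where
\[
 u-u_0\ind=R^0(z)(f-u_0\ind),\qquad\mu_0(u_0-f_0)=\sum_{i\ne0}\mu_i(f_i-u_i).
\]
If $(f_0,f)$ has norm one, then $|f_0|\le\mu_0^{-1/p}$ and $\mu_0|u_0-f_0|\lesssim1+|u_0|$. Hence $|u_0|\lesssim\mu_0^{-1/p}$ and $\mu_0^{1/p}|u_0-f_0|\lesssim\mu_0^{1/p-1}$. So this family differs from $1\oplus R^0(z)$ by $o(1)$ as $\mu_0\to\infty$, uniformly in $z$.

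All errors in Steps 2 to 4 can be made as small as we wish. We obtain a network with $\fs\le\max\{K,1/\cos\theta\}+1$ and $\fr\ge\fr(B)-1$.
\end{proof}

\section{Proof of Theorem~\ref{C}}\label{S8}

Let $d\ge3$ and $2<p<2^*$, and let $\theta$ be as in Proposition~\ref{P:net}. The set
\[
 \Sigma=\{\alpha\ne0:\Re(1/\alpha)\ge1,\ |1/\alpha|\le3/\cos\theta\}
\]
is a compact subset of the open right half-plane and contains $1$.

A \emph{chamber} is a bounded domain $O$ with a measurable coefficient $a:O\to\Sigma$, such that $O$ contains finitely many open dyadic cubes of equal size that cover it up to a null set. We write $R_O$, $\fs(O)$ and $\fr(O)$ for the objects associated with $-\div(a\nabla\,\cdot\,)$ with form domain $\W^{1,2}(O)$. On a chamber, $\W^{1,2}$ embeds compactly into $\L^p$. For $u=R_O(z)f$ and $z\in\IC_+$ we have
\begin{equation}\label{energy}
 \|u\|_2+|z|^{-1/2}\|\nabla u\|_2\lesssim\|f\|_2.
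\end{equation}

\begin{lemma}\label{L:short}
There is $K_0\ge1$, depending only on $d,p,\theta$, such that $\|R_O(z)\|_{p\to p}\le K_0$ whenever $z\in\IC_+$ and $|z|^{-1/2}$ is at most the side length of the cubes of $O$.
\end{lemma}

\begin{proof}
Subdivide into cubes $Q\subseteq O$ of side length $s\simeq|z|^{-1/2}$. Davies' method with the weights $\exp(-c\dist(\cdot,Q)/s)$ gives
\[
 \|u\|_{\L^2(Q)}+s\|\nabla u\|_{\L^2(Q)}\lesssim\sum_{Q'}\e^{-c\dist(Q,Q')/s}\|f\|_{\L^2(Q')}.
\]
By Sobolev's inequality on $Q$ and H\"older's inequality on $Q'$, we may replace the left-hand side by $\|u\|_{\L^p(Q)}$ and the norms on the right by $\|f\|_{\L^p(Q')}$. Young's inequality on $\mathbb Z^d$ completes the proof.
\end{proof}

\subsection{Joining chambers}
Approximating a graph by weakly connected rooms is a classical device, see for instance \cite{CdV}. We need complex conductances and uniformity in the spectral parameter.

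\begin{lemma}\label{L:join}
Let the disjoint chambers $O_i$ be the vertices of a $\theta$-network with masses $\mu_i=|O_i|$ and generator $G=\mu^{-1}C$. Suppose that there are disjoint balls $B_e$, one for each edge $e=\{i,j\}$, such that a hyperplane cuts $B_e$ into two open half-balls, contained in $O_i$ and $O_j$ respectively, on which the coefficients equal $1$.

Then for small $\eta>0$ there is a chamber $O^\eta$, obtained from $\bigcup_iO_i$ by adding a small flat disc in each $B_e$ and changing the coefficient inside $B_e$ only, with the following properties as $\eta\to0$.
\begin{enumerate}
\item[(i)] $\limsup\fs(O^\eta)\le\max\{K_0,\fs(G),\max_i\fs(O_i)\}$.
\item[(ii)] $R_{O^\eta}(z)f\to\bigoplus_iR_{O_i}(z)f$ in $\L^p$, for $z\in\IC_+$ and $f\in\L^p$.
\item[(iii)] $R_{O^\eta}(\eta z)f\to R_G(z)f$ in $\L^p$, for $z\in\IC_+$ and $f$ constant on each $O_i$.
\end{enumerate}
The coefficient takes one new value in $B_e$, which depends only on $\theta$ and $\arg c_e$.
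\end{lemma}

\begin{proof}
\emph{Step 1: The openings.} Let $k_d>0$ be the Newtonian capacity in $\R^d$ of a flat $(d-1)$-dimensional unit disc. Fix an edge $e=\{i,j\}$. Define $\zeta_e$, $\alpha_e$ and $\rho$ by
\[
 \zeta_e=\cos\theta\,\frac{c_e}{|c_e|},\qquad\frac1{\alpha_e}=\frac2{\zeta_e}-1,\qquad\frac{k_d}4\rho^{d-2}\zeta_e=\eta c_e.
\]
Then $\alpha_e\in\Sigma$. We add the open disc of radius $\rho$ that lies in the separating hyperplane and is concentric with $B_e$.

Let $\pi_\rho$ be the capacitary potential of this disc in $\R^d$. Let $\vartheta\in C_0^\infty(B_e)$ be a fixed radial function with $0\le\vartheta\le1$ and $\vartheta=1$ near the centre. Put $\chi_e=\frac12\vartheta\pi_\rho$ on $B_e\cap O_i$ and $\chi_e=1-\frac12\vartheta\pi_\rho$ on $B_e\cap O_j$. The two definitions agree on the disc. We change the coefficient to $\alpha_e$ on $\{1/4<\chi_e<3/4\}$. This set lies within distance $O(\rho)$ of the centre.

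We have $-\Delta(\vartheta\pi_\rho)=\varsigma_\rho-\omega_\rho$, where $\varsigma_\rho$ is the equilibrium measure and $\omega_\rho$ is a smooth even function supported in $\operatorname{supp}\nabla\vartheta$. Moreover $|\omega_\rho|\lesssim\rho^{d-2}$ and $\int\omega_\rho=k_d\rho^{d-2}$.

Given $u\in\W^{1,2}(O^\eta)$, let $\bar u$ be the function that equals the mean $\bar u_i$ of $u$ on each $O_i$. Let $\tilde u\in\W^{1,2}(B_e)$ be the even extension of $u|_{B_e\cap O_i}$ minus the even extension of $u|_{B_e\cap O_j}$. It has zero trace on the disc, so
\begin{equation}\label{flux}
\begin{split}
 \int_{B_e}\nabla u\cdot\nabla\chi_e&=\frac14\int_{B_e}\nabla\tilde u\cdot\nabla(\vartheta\pi_\rho)=-\frac14\int_{B_e}\tilde u\,\omega_\rho\\
 &=\frac{k_d}4\rho^{d-2}(\bar u_j-\bar u_i)+O(\eta\|u-\bar u\|_2).
\end{split}
\end{equation}

\emph{Step 2: Test functions.} Let $F_e$ be the Lipschitz function on $[0,1]$ with $F_e(0)=0$, $F_e'=\zeta_e/\alpha_e$ on $(1/4,3/4)$, and $F_e'=\zeta_e$ elsewhere. Then $F_e(1)=1$ and $a\nabla F_e(\chi_e)=\zeta_e\nabla\chi_e$.

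For a vector $\xi=(\xi_i)$, define $w_\xi=\xi_i+(\xi_j-\xi_i)F_e(\chi_e)$ on $B_e$ and $w_\xi=\xi_i$ on the rest of $O_i$. Then $w_\xi\in\W^{1,2}(O^\eta)$, and $w_\xi\to\xi_i$ boundedly and almost everywhere on $O_i$. By \eqref{flux},
\begin{equation}\label{limit}
 \int_{O^\eta}a\nabla u\cdot\nabla w_\xi=\eta\sum_i(C\bar u)_i\xi_i+O(\eta|\xi|\|u-\bar u\|_2).
\end{equation}

\emph{Step 3: Passage to the limit.} Let $\eta_n\to0$, $z_n\in\IC_+$, $\|f_n\|_p\le1$ and $u_n=R_{O^{\eta_n}}(z_n)f_n$. We pass to subsequences freely. If $|z_n|\to\infty$, Lemma~\ref{L:short} applies. Otherwise, by \eqref{energy} and compactness on each $O_i$, we may assume $u_n\to u$ in $\L^p$ and weakly in each $\W^{1,2}(O_i)$, and $f_n\to f$ weakly in $\L^p$.

Suppose that $z_n\to z\ne0$. Functions vanishing near the centres of the balls are dense in $\W^{1,2}(O_i)$. Extended by zero, they are admissible test functions for large $n$. Hence $u=\bigoplus_iR_{O_i}(z)f$.

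Suppose that $z_n\to0$. Then $u=\bar u$ by \eqref{energy}. Testing with $w_\xi$ and using \eqref{limit}, we get
\[
 z_n\big(\mu(u-\bar f)+o(1)\big)+\eta_n\big(Cu+o(1)\big)=0.
\]
There are three cases.
\begin{itemize}
\item If $z_n/\eta_n\to z\in\IC_+$, then $u=R_G(z)\bar f$.
\item If $|z_n|/\eta_n\to\infty$, then $u=\bar f$.
\item If $z_n/\eta_n\to0$, then $Cu=0$. So $u$ is constant, and it equals the global mean of $f$ because $\int u_n=\int f_n$.
\end{itemize}
In every case $\|u\|_p$ is bounded by the right-hand side of (i). The identification of the limits also proves (ii) and (iii).
\end{proof}

\subsection{Construction of the domain}

\subsubsection*{Step 1: Chambers with large $\fr$}
Take a network from Proposition~\ref{P:net} and relabel its vertices as $1,\dots,n$. By the resolvent identity, $z(z\mu+C)^{-1}$ depends continuously on $\mu$, uniformly in $z\in\IC_+$. We may therefore assume that the masses are rational, at the cost of replacing $K'$ by $K'+1$. After scaling, they are integers $\mu_i=2n+h_i$ with $h_i\ge1$.

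Let $O_i$ be the product of $(0,1)^{d-3}$, in the last coordinates, with the interior of the union of the three boxes
\begin{gather*}
 [i-1,i]\times[0,n]\times[0,1],\qquad[0,n]\times[i-1,i]\times[1,2],\\
 [i-1,i]\times[0,1]\times[-h_i,0].
\end{gather*}
With $a=1$, these are disjoint chambers of volume $\mu_i$. For $i<j$, the chambers $O_i$ and $O_j$ meet along the face $(i-1,i)\times(j-1,j)\times\{1\}\times(0,1)^{d-3}$. We take for $B_e$ the ball of radius $1/2$ about its centre.

The Neumann heat semigroup on $O_i$ is symmetric and Markovian. By Stein interpolation, $\fs(O_i)$ is bounded by a constant depending only on $p$. Parts (i) and (iii) of Lemma~\ref{L:join} now provide a constant $K_1$ and chambers $U_N$, $N\ge1$, with
\[
 \fs(U_N)<K_1,\qquad\fr(U_N)>N.
\]
Each $U_N$ lies below the hyperplane $\{x_3=2\}$ and has a flat face in it, near which $a=1$. We enlarge $K_1$ so that it exceeds $K_0$, $3$ and $\fs(\Omega_0)$, where $\Omega_0=(0,1)^d$ with $a=1$.

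Next, we shrink each $U_N$ by a power of $2$ and translate it by a dyadic vector. We arrange that the $U_N$ are disjoint, lie in a bounded set, and have their top faces inside the face $\{x_3=0\}$ of $\Omega_0$. Shrinking further if necessary, we find for each $N$ finitely many $z_{N,j}\ge2$ and $f_{N,j}\in\L^p(U_N)$ such that
\begin{equation}\label{wit}
 \Big\|\Big(\sum_j|f_{N,j}|^2\Big)^{1/2}\Big\|_p=1,\qquad\Big\|\Big(\sum_j|R_{U_N}(z_{N,j})f_{N,j}|^2\Big)^{1/2}\Big\|_p>N.
\end{equation}

\subsubsection*{Step 2: Attaching the chambers}
Choose disjoint small balls centred on the top faces of the $U_N$. Inductively, we obtain $\Omega_M$ by joining $\Omega_{M-1}$ and $U_M$ in the $M$-th ball, using Lemma~\ref{L:join} for a network with a single edge of conductance $1$. For that network, $R_G(z)=P+\frac z{z+\lambda'}(1-P)$, where $P$ is the averaging projection and $\lambda'>0$. Hence $\fs(G)\le3$.

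By (i) and (ii), we can choose $\eta$ so small that $\fs(\Omega_M)<K_1$ and
\begin{equation}\label{close}
 \sum_{N\le M}\sum_j\big\|\big(R_{\Omega_M}-R_{\Omega_{M-1}}\oplus R_{U_M}\big)(z_{N,j})f_{N,j}\big\|_p\le2^{-M}.
\end{equation}
Here and below, functions are extended by zero.

\subsubsection*{Step 3: The limit}
The set $\Omega=\bigcup_M\Omega_M$ is a bounded domain. At each point the coefficients $a_M$ of $\Omega_M$ are eventually constant in $M$. Their limit $a$ takes finitely many values in $\Sigma$. Let $B=-\div(a\nabla\,\cdot\,)$ with form domain $\W^{1,2}(\Omega)$.

Fix $z\in\IC_+$ and $f\in\L^p(\Omega)$, and put $u_M=R_{\Omega_M}(z)(f|_{\Omega_M})$. By \eqref{energy}, the zero extensions of $u_M$ and $\nabla u_M$ are bounded in $\L^2(\Omega)$. Since the open sets $\Omega_M$ increase to $\Omega$, any weak accumulation point has the form $(u,\nabla u)$ with $u\in\W^{1,2}(\Omega)$. Restrictions of functions in $\W^{1,2}(\Omega)$ are admissible test functions on $\Omega_M$, so $u=R_B(z)f$.

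It follows that $\fs(B)\le K_1$. Therefore $-L=-(1+B)$ generates a bounded analytic semigroup on $\L^p(\Omega)$. On the other hand, \eqref{wit} and \eqref{close} give
\[
 \Big\|\Big(\sum_j|R_B(z_{N,j})f_{N,j}|^2\Big)^{1/2}\Big\|_p\ge N-1\qquad(N\ge1).
\]
By \eqref{nec}, $L$ has neither maximal regularity nor a bounded $\H^\infty$-calculus on $\L^p(\Omega)$. For $2_*<p<2$ we take the adjoint of the example for $p'$, which replaces $a$ by $\bar a$. \qed

\end{document}
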